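\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title{On Optimum Strategies for Witsenhausen's Counterexample\\ From a Signal Detection Perspective}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Witsenhausen's two--stage control problem, with control weight $k^2$ and a Gaussian initial state of variance $\sigma^2$. Its optimum cost has been known only within a constant factor, and the sloped staircases suggested by numerical searches have been proved only locally optimal. We solve the problem in the regime of cheap control and large variance, where the counterexample was first exhibited. For every $k$ below an absolute constant, the optimum cost converges, as $\sigma\to\infty$, to exactly the cost of one periodic sloped staircase. Every globally optimal controller consists of near copies of its step, outside a set of vanishing probability. In Witsenhausen's limit, $\sigma=1/k\to\infty$, the optimum cost is
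$$\tfrac23k^2\left[\ln(1/k^2)+\tfrac12\ln\ln(1/k^2)+1+\ln(3\sqrt\pi)+o(1)\right].$$
The converse treats the second controller as a detector for a long chain of hypotheses. We also show that a plain uniform quantizer is optimal within a factor $1+o(1)$ as $k\to0$, uniformly in $\sigma$, and we extend this first--order result to every finite dimension.

\medskip\noindent
{\bf Index Terms:} Witsenhausen's counterexample, decentralized control, quantization, Ziv--Zakai bound, threshold effect, periodic minimizers.
\end{abstract}

\section{Introduction}

Much of the literature on decentralized stochastic control goes back to an example of Witsenhausen \cite{W68}. One controller observes a state $X\sim\mathcal N(0,\sigma^2)$ and moves it to $f(X)$. A second controller sees only $f(X)+Z$, where $Z\sim\mathcal N(0,1)$ is independent of $X$, and tries to cancel the state. The cost is
\begin{equation}\label{cost}
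J(f,g)=k^2\,\E[f(X)-X]^2+\E[f(X)-g(f(X)+Z)]^2 .
\end{equation}
Witsenhausen proved that the infimum $J^*(k,\sigma)$ over all Borel pairs $(f,g)$ is attained. He also proved that, although the system is linear, quadratic and Gaussian, affine strategies need not be optimal. When $\sigma=1/k\to\infty$, the best affine cost tends to $1$, whereas a two--level quantizer achieves about $0.40$.

As for upper bounds, Mitter and Sahai \cite{MS99} showed that quantizers with many levels can beat affine strategies by an unbounded factor. Numerical searches \cite{BPZ01,LLH01,MAR14} lead to staircases whose steps are slightly sloped, and such staircases are commonly conjectured to be optimal. Wu and Verd\'u \cite{WV11} proved that an optimal $f$ is strictly increasing, so that exactly flat steps are ruled out. Ajorlou and Jadbabaie \cite{AJ16} proved, in a regime of large variance, that there are {\it locally} optimal sloped quantizers.

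Lower bounds have been harder to obtain, as the problem is not convex. Witsenhausen's own bound reveals $|X|$ to the second controller, which leaves two hypotheses. It tends to zero as $\sigma\to\infty$. Grover, Park and Sahai \cite{GPS13} combined rate--distortion arguments with a change of the noise variance. They showed that linear and lattice strategies together come within a constant factor of the optimum, for all parameters and in all dimensions. In the scalar case their factor is numerically at most $8$. To the best of our knowledge, neither the leading constant of $J^*$ in Witsenhausen's limit nor the global optimality of a staircase has been established.

We answer both questions by adapting an idea from parameter modulation. Merhav \cite{M12}, building on Ziv and Zakai \cite{ZZ69} and on Chazan, Zakai and Ziv \cite{CZZ75}, regards an accurate estimator as a detector for an entire grid of hypotheses, and averages over shifts of the grid. This bounds the gross errors for all modulators at once, and quantization followed by detection meets the bound. In (\ref{cost}), $f$ is a modulator and $g$ is an estimator. We show that the points at which $g$ is accurate necessarily form a sparse chain of hypotheses. The detection errors between neighbors in the chain then determine its best spacing.

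Our basic result (Section 2) is that for all $k\le k_0$ and all $\sigma>0$,
\begin{equation}\label{main}
J_\infty(k)-\frac{Ck^2\ln^{3/2}(1/k^2)}{\sigma}\le J^*(k,\sigma)\le J_\infty(k).
\end{equation}
Here $k_0$ and $C$ are absolute constants. The quantity $J_\infty(k)$ is the mean cost of a periodic staircase with one jump per period, which is the unique solution of a convex problem, and
\begin{equation}\label{expansion}
J_\infty(k)=\frac23k^2\left[\ln\frac1{k^2}+\frac12\ln\ln\frac1{k^2}+1+\ln(3\sqrt\pi)+o(1)\right],\qquad k\to0 .
\end{equation}
For fixed $k\le k_0$, the two sides of (\ref{main}) meet as $\sigma\to\infty$. In Section 3 we deduce the staircase form of every optimal controller. In Section 4 we treat arbitrary variance, vector states and other distributions.

The relation to the closest work is as follows. (i) As $k\to0$, the constant factor of \cite{GPS13} is replaced by $1+o(1)$. (ii) The local optimality in \cite{AJ16} is replaced by a description of all global optima. (iii) In \cite{M12} the grid is chosen in advance and only an exponent is sought. Here the grid is dictated by the unknown controller, and its regularity has to be proved. For that purpose we first localize the spacings and then use convexity, a plan familiar from one--dimensional crystallization \cite{GR79}. The reduction to the risk function of $g$ is taken from \cite{W68}.

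\section{Problem Formulation and the Basic Result}

Put $\eps=k^2$ and $L=\ln(1/\eps)$, and let $\phi$ be the standard normal density. Throughout, $k\le k_0$, where $k_0$ is a sufficiently small absolute constant. The letters $c,C$ denote positive absolute constants. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to0$. They are uniform in everything else, including $\sigma$, the strategy and the number of steps.

The cost of confusing two hypotheses at distance $d$ is measured by
\begin{equation}\label{A}
A(d)=d^2\int_\R\frac{\phi(y)\phi(y-d)}{\phi(y)+\phi(y-d)}\dd y
=\frac{d^2}{2}e^{-d^2/8}\int_\R\frac{\phi(y)\dd y}{\cosh(yd/2)} .
\end{equation}
This function is continuous and positive for $d>0$, and $A(d)\sim d^2/2$ as $d\to0$. Since $\int_\R\dd y/\cosh(yd/2)=2\pi/d$,
\begin{equation}\label{Aasym}
A(d)=\sqrt{\pi/2}\;d\,e^{-d^2/8}\,[1+O(d^{-2})],\qquad d\to\infty .
\end{equation}
Let $\Delta$ be the larger root of $\sqrt{\pi/2}\,\Delta e^{-\Delta^2/8}=2\eps/3$. Then $\Delta^2/8=L+\frac12\ln(9\pi L)+o(1)$, and so
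\begin{equation}\label{J0}
J_0:=\eps\left(\frac{\Delta^2}{12}+\frac23\right)=\frac23\eps\left[L+\frac12\ln(9\pi L)+1+o(1)\right].
\end{equation}

A {\it step} is a triple $\xi=(\alpha,\beta,\psi)\in\R^2\times L^2[0,1]$ such that
\begin{equation}\label{S}
\Big|\alpha-\frac\Delta2\Big|\le\frac{13}{\Delta},\qquad
\Big|\beta-\frac\Delta2\Big|\le\frac{13}{\Delta},\qquad
|\psi|\le3\eps\Delta,\qquad \int_0^1\psi=0 .
\end{equation}
Its length is $p=\alpha+\beta$. When placed at a point $b$, it is the map
$$b+sp\mapsto b+\alpha+\psi(s),\qquad 0\le s<1,$$
and $b+\alpha$ is called its {\it level}. The steps form a closed convex set $\calS$. We use the norm
$$|\xi|^2=\eps(\alpha^2+\beta^2)+\|\psi\|^2,$$
where $\|\cdot\|$ is the norm of $L^2[0,1]$.

Lay $n$ steps end to end and repeat them periodically in both directions. This gives a {\it staircase} $f$, with $f(u+\ell)=f(u)+\ell$, where $\ell=p_1+\dots+p_n$. Its cost per period, under a flat prior and with the best second controller, is
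\begin{equation}\label{Fn}
F_n(\xi_1,\dots,\xi_n)=\eps\int_0^\ell[f(u)-u]^2\dd u+\int_0^\ell\min_{v\in\R}\int_\R[v-f(u)]^2\phi(y-f(u))\dd u\dd y .
\end{equation}
Any interval of length $\ell$ may replace $[0,\ell]$. Define
\begin{equation}\label{Jinf}
J_\infty=J_\infty(k)=\inf_{\xi\in\calS}\frac{F_1(\xi)}{\alpha+\beta}.
\end{equation}
For an upper estimate, take $\xi=(\Delta/2,\Delta/2,0)$. Write the posterior variance in (\ref{Fn}) as a sum over pairs of levels, and keep only the two relevant terms in each denominator. This gives
\begin{equation}\label{Jup}
J_\infty\le\frac{\eps\Delta^2}{12}+\sum_{\nu\ge1}A(\nu\Delta)=J_0+o(\eps).
\end{equation}
The next lemma, proved in Appendix A, says that nothing is gained by using unequal steps.

\begin{lemma}\label{convex}
The infimum in (\ref{Jinf}) is attained at a unique $\xi^*\in\calS$. For every $n$ and all $\xi_1,\dots,\xi_n\in\calS$,
$$F_n(\xi_1,\dots,\xi_n)\ge J_\infty\ell+\frac\Delta4\sum_{j=1}^n|\xi_j-\xi^*|^2 .$$
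\end{lemma}

We begin with the converse, which makes no assumption on the strategy.

\begin{theorem}\label{converse}
Let $k\le k_0$. For every $\sigma>0$ and every Borel pair $(f,g)$,
$$J(f,g)\ge J_\infty(k)-\frac{C\eps L^{3/2}}{\sigma}.$$
\end{theorem}

\noindent{\it Proof.}
We may assume that the cost is finite and that $g$ is the conditional mean of $f(X)$ given $f(X)+Z$. Then $g$ grows at most linearly. Indeed, let $q$ be the density of $f(X)+Z$, and choose $B$ with $\Pr\{|f(X)|\le B\}\ge1/2$. Jensen's inequality gives
$$e^{(y-g(y))^2/2}\le\phi(0)/q(y)\le2e^{(|y|+B)^2/2}.$$
Hence the risk function
$$K(x)=\int_\R[g(y)-x]^2\phi(y-x)\dd y$$
is finite and smooth. Let $K^+(x)$ and $K^-(x)$ be the parts of this integral over $y>x$ and $y<x$. Put
\begin{equation}\label{V}
V(u)=\min_x\{\eps(x-u)^2+K(x)\}.
\end{equation}
Then $J(f,g)\ge\E V(X)$. The density of $X$ equals $\int_0^{\phi(0)/\sigma}1\{u\in I_t\}\dd t$, where the superlevel sets $I_t$ are bounded intervals. It therefore suffices to prove that, for every bounded interval $I$,
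\begin{equation}\label{goal}
\int_I[V(u)-J_\infty]\dd u\ge-C\eps\Delta^3 .
\end{equation}

\medskip\noindent{\it 1. Detection inequalities.}
Let $x'=x+d$, with $d>0$. For $w,w'>0$ and any $v$,
$$w(v-x)^2+w'(v-x')^2\ge \frac{d^2ww'}{w+w'}.$$
Take $v=g(y)$, $w=\phi(y-x)$ and $w'=\phi(y-x')$. Integration over $\R$ and over $(x,x')$ gives, respectively,
\begin{align}
K(x)+K(x')&\ge A(d),\label{two}\\
K^+(x)+K^-(x')&\ge A(d)-d^2e^{-d^2/2}.\label{one}
\end{align}
In (\ref{one}), each omitted tail is at most $d^2\Pr\{Z>d\}\le d^2e^{-d^2/2}/2$.

Suppose that $K(x),K(x')\le\eps\Delta^2$. Then $A(d)\le2\eps\Delta^2=o(1)$, so $d$ is either small or large. If it is small, $A(d)\ge d^2/3$. If it is large and $d\le\Delta$, then (\ref{Aasym}) gives $(d/\Delta)e^{(\Delta^2-d^2)/8}\le4\Delta^2$. This forces first $d\sim\Delta$, and then $\Delta^2-d^2\le8\ln L+O(1)$. Thus
\begin{equation}\label{dich}
d^2\le3[K(x)+K(x')]\qquad\text{or}\qquad d\ge\Delta':=\sqrt{\Delta^2-9\ln L}.
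\end{equation}

\medskip\noindent{\it 2. The chain of hypotheses.}
By (\ref{dich}), the set $\{K\le\eps\Delta^2\}$ splits into compact classes of diameter at most $\sqrt{6\eps}\,\Delta$, at mutual distances at least $\Delta'$. We call them {\it wells}. If $x$ lies between two points $x_1,x_2$ of one well, then
$$\phi(y-x)\le e^{(x_1-x_2)^2/8}\max_i\phi(y-x_i),$$
and therefore $K(x)=O(\eps\Delta^2)$. With $\eta=g(x+Z)-x$, differentiation gives
\begin{equation}\label{K2}
K''(x)=\E[2-4\eta Z+\eta^2(Z^2-1)]\ge2-4\sqrt{K(x)}-K(x).
\end{equation}
So $K''\ge1$ on the convex hull of each well, and each well is an interval.

Number the wells from left to right. Let $a_j$, the {\it bottom} of well $j$, be the minimizer of $K$ on it. The $a_j$ are our hypotheses. On well $j$ we have $K(x)\ge K(a_j)+(x-a_j)^2/2$. With $\eps'=\eps/(1+2\eps)$, it follows that
\begin{equation}\label{wellbound}
\eps(x-u)^2+K(x)\ge K(a_j)+\eps'(u-a_j)^2\qquad\text{for $x$ in well $j$}.
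\end{equation}
Outside the wells the left side exceeds $\eps\Delta^2$.

Call $[a_j,a_{j+1}]$ {\it gap} $j$, and let $d_j\ge\Delta'$ be its length. For $u$ in this gap, wells other than $j$ and $j+1$ give a value of at least $\eps\Delta^2/2$. Hence, for $0\le t\le d_j$,
\begin{equation}\label{Vlow}
V(a_j+t)\ge\min\left\{\eps\Delta^2/2,\ K(a_j)+\eps't^2,\ K(a_{j+1})+\eps'(d_j-t)^2\right\}.
\end{equation}

\medskip\noindent{\it 3. The cost of one gap.}
Define
$$\kappa_j^\pm=\min\{K^\pm(a_j),\eps L^{1/4}\},\qquad\kappa_j=\kappa_j^++\kappa_j^-\le K(a_j),\qquad H_j=\frac\Delta2(\kappa_j^+-\kappa_j^-),$$
and
$$\Gamma_j=\int_{a_j}^{a_{j+1}}V(u)\dd u+H_j-H_{j+1}.$$
The terms $H_j$ telescope. Their purpose is to charge each gap for the detection errors made across it.

Suppose first that $d_j>1.1\Delta$. Drop $K(a_j)$ and $K(a_{j+1})$ from (\ref{Vlow}). The average of the resulting bound over the gap is nondecreasing in $d_j$, so it is at least $\eps'(1.1\Delta)^2/12$. Since $|H_j|\le\eps\Delta L^{1/4}$,
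\begin{equation}\label{long}
\Gamma_j-J_0d_j\ge c\,\eps\Delta^2d_j .
\end{equation}

Suppose next that $d_j\le1.1\Delta$. Replace $K(a_j)$ and $K(a_{j+1})$ in (\ref{Vlow}) by $\kappa_j$ and $\kappa_{j+1}$. The first entry of the minimum is then inactive. Integrating the lower envelope of the two parabolas,
\begin{align*}
\int_{a_j}^{a_{j+1}}V&\ge\frac{\eps'd_j^3}{12}+\frac{d_j}2(\kappa_j+\kappa_{j+1})-\frac{(\kappa_j-\kappa_{j+1})^2}{4\eps'd_j}\\
&\ge\frac{\eps d_j^3}{12}+\frac\Delta2(\kappa_j+\kappa_{j+1})-o(\eps\Delta),
\end{align*}
where we used $\kappa_j\le2\eps L^{1/4}$ and $d_j/\Delta\ge1-O(L^{-1}\ln L)$. Put
$$\tau_j=\frac{d_j^2-\Delta^2}8\ge-\frac98\ln L,\qquad\omega_j=\frac{3}{2\eps}(\kappa_j^++\kappa_{j+1}^-).$$
We have $\eps d_j^3/12-J_0d_j=\frac23\eps d_j(\tau_j-1)$. The product $(d_j-\Delta)(\tau_j-1)$ is negative only for $0<\tau_j<1$, where it is $O(1/\Delta)$. Therefore
\begin{equation}\label{short}
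\Gamma_j-J_0d_j\ge\tfrac23\eps\Delta\,[\tau_j-1+\omega_j-o(1)].
\end{equation}
By (\ref{one}), (\ref{Aasym}) and the definition of $\Delta$,
\begin{equation}\label{omega}
\omega_j\ge\min\{L^{1/4},e^{-\tau_j}\}-o(1).
\end{equation}
Now $\tau-1+e^{-\tau}\ge0$, and $L^{1/4}$ dominates $\ln L$. Together with (\ref{long}), this shows that every gap satisfies
\begin{equation}\label{every}
\Gamma_j\ge[J_0-o(\eps)]\,d_j .
\end{equation}

\medskip\noindent{\it 4. Runs of regular gaps.}
The loss in (\ref{every}) is incurred once per gap, so it must be removed if the result is to be exact. Call gap $j$ {\it regular} if $\Gamma_j-J_0d_j\le\eps d_j$. For such a gap, (\ref{long}) and (\ref{short}) give $d_j\le1.1\Delta$ and $\tau_j+\omega_j\le2.7$. Then (\ref{omega}) gives $-2\le\tau_j\le3$, so $\omega_j\le5$. In particular, neither $\kappa_j^+$ nor $\kappa_{j+1}^-$ is truncated, and
\begin{equation}\label{reg}
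|d_j-\Delta|\le13/\Delta,\qquad K^+(a_j)+K^-(a_{j+1})\le4\eps .
\end{equation}
Call a well {\it regular} if it lies between two regular gaps. In Appendix B we close a run of regular wells into a periodic staircase and apply Lemma \ref{convex}, with the following result.

\begin{lemma}\label{run}
Let wells $0,1,\dots,n$ be regular, $n\ge1$. There are points $b_j\in(a_{j-1},a_j)$, $1\le j\le n$, with the following properties. On $[a_0,a_n]$, away from these points, the minimizer in (\ref{V}) is unique and smooth in $u$, with derivative $\eps[1+O(\sqrt\eps\Delta)]$. At each $b_j$ it jumps by $\Delta+O(1/\Delta)$. Its restriction to $(b_j,b_{j+1})$ is a step $\xi_j\in\calS$, for $1\le j<n$. Finally, uniformly in $n$,
$$\sum_{j=0}^{n-1}(\Gamma_j-J_\infty d_j)\ge\frac\Delta4\sum_{j=1}^{n-1}|\xi_j-\xi^*|^2-o(\eps\Delta).$$
\end{lemma}

\noindent{\it 5. Summation.}
Let $\calR$ be what remains of $I$ after removing the gaps contained in $I$. It consists of at most two intervals, with no bottom in their interiors. By (\ref{wellbound}), $V\ge\eps\Delta^2/2\ge J_\infty+\eps$ at distance $\Delta$ or more from all bottoms. This excludes a part of $\calR$ of length at most $4\Delta$. Thus $\int_\calR(V-J_\infty)\ge\eps|\calR|-C\eps\Delta^3$.

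Divide the gaps contained in $I$ into irregular gaps and maximal runs of regular gaps. By (\ref{Jup}), an irregular gap has $\Gamma_j-J_\infty d_j\ge\frac34\eps d_j$. In each run, apply (\ref{every}) and (\ref{Jup}) to the first and last gaps, and Lemma \ref{run} to the others, if any. The run then loses only $o(\eps\Delta)$, whatever its length. The number of runs exceeds the number of irregular gaps by at most one, and $d_j\ge\Delta/2$. The irregular gaps therefore absorb all of these losses but one. Summing, we obtain
\begin{equation}\label{master}
\int_I(V-J_\infty)\ge\frac\eps2\Big(|\calR|+\sum_{\rm irregular}d_j\Big)+\frac\Delta4\sum_j|\xi_j-\xi^*|^2-C\eps\Delta^3,
\end{equation}
where the last sum is over the steps supplied by Lemma \ref{run}. This proves (\ref{goal}), and with it Theorem \ref{converse}. $\Box$

\medskip
The matching direct result follows by averaging over the position of the staircase. Let $f^*$ be the staircase generated by $\xi^*$, and let $p^*$ be its period.

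\begin{theorem}\label{direct}
Let $k\le k_0$. For every $\sigma>0$, some translate of $f^*$, with a suitable second controller, has cost at most $J_\infty(k)$. Consequently, (\ref{main}) holds and
$$\lim_{\sigma\to\infty}J^*(k,\sigma)=J_\infty(k).$$
Moreover, $J_\infty(k)$ has the expansion (\ref{expansion}). So does $J^*(k,\sigma)$ whenever $\sigma/L^{3/2}\to\infty$, and in particular when $\sigma=1/k$.
\end{theorem}

\noindent{\it Proof.}
Let $g^*(y)$ be the minimizing $v$ in (\ref{Fn}). Then $g^*(y+p^*)=g^*(y)+p^*$, so the function
$$P(u)=\eps[f^*(u)-u]^2+\E[f^*(u)-g^*(f^*(u)+Z)]^2$$
has period $p^*$. By periodicity, the ranges of $u$ and $y$ in the double integral of (\ref{Fn}) may be interchanged. Hence the mean of $P$ is $F_1(\xi^*)/p^*=J_\infty$. The pair $t+f^*(\cdot-t)$, $t+g^*(\cdot-t)$ has cost $\E P(X-t)$, whose average over $t\in[0,p^*]$ is $J_\infty$. Some $t$ does at least as well as this average. Theorem \ref{converse} now gives (\ref{main}).

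Next, repeat the summation in the proof of Theorem \ref{converse}, using only (\ref{every}). This gives $J^*(k,\sigma)\ge J_0-o(\eps)-C\eps\Delta^3/\sigma$. Letting $\sigma\to\infty$, we get $J_\infty\ge J_0-o(\eps)$. With (\ref{Jup}) and (\ref{J0}), this is (\ref{expansion}). The last assertion follows from (\ref{main}). $\Box$

\section{Discussion}

We now examine what the two theorems imply about the optimal controllers, and where the argument stops.

\subsection{The Shape of the Optimal Controllers}

The positive terms in (\ref{master}) were discarded in the proof of Theorem \ref{converse}. Keeping them yields the sloped staircase.

\begin{theorem}\label{shape}
Let $k\le k_0$, $\sigma>0$ and $0<\theta\le1$, and let $(f,g)$ be any optimal pair. After a change of $f$ on a null set, there is a union $\calG$ of disjoint intervals, with
$$\Pr\{X\notin\calG\}\le\frac{CL^{3/2}}{\theta^2\sigma},$$
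such that on each of these intervals:
\begin{enumerate}
\item $f$ is smooth, and $f'=k^2[1+O(k\sqrt L)]$;
\item $f$ jumps by $\Delta+O(1/\Delta)$ at both endpoints;
\item $f$ is a step $\xi$ with $|\xi-\xi^*|\le\theta k$. In particular, its length is within $2\theta$ of $p^*$.
\end{enumerate}
\end{theorem}

\noindent{\it Proof.}
By optimality, $g$ is almost everywhere the conditional mean, and $f(u)$ is a minimizer in (\ref{V}) for almost every $u$. Also $\E V(X)=J^*\le J_\infty$. Let $\calG$ be the union of the intervals $(b_j,b_{j+1})$ for which wells $j-1,j,j+1$ are regular and $|\xi_j-\xi^*|\le\theta k$. The three properties hold by Lemma \ref{run}.

The steps counted in (\ref{master}) cover each run, except for a length of at most $4\Delta$. Each step has length at most $2\Delta$. Hence
$$|I\setminus\calG|\le|\calR|+C\sum_{\rm irregular}d_j+4\Delta+\frac{2\Delta}{\theta^2\eps}\sum_j|\xi_j-\xi^*|^2 .$$
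By (\ref{master}), $c\,\theta^2\eps|I\setminus\calG|\le\int_I(V-J_\infty)+C\eps\Delta^3$. Integration over the superlevel sets of the density of $X$ gives $c\,\theta^2\eps\Pr\{X\notin\calG\}\le C\eps\Delta^3/\sigma$. $\Box$

\medskip
Taking $\sigma\to\infty$ and $\theta=\sigma^{-1/4}$ shows that $\xi^*$ is a limit of such steps. So $f^*$ too has slope $k^2[1+O(k\sqrt L)]$ between its jumps. Since $\xi^*$ is unique, it is invariant under reflection: $\alpha^*=\beta^*$ and $\psi^*(1-s)=-\psi^*(s)$.

\subsection{The Threshold Effect and the Number of Hypotheses}

Eq.\ (\ref{dich}) is a threshold effect. An estimator can be very accurate at two points only if they nearly coincide or are at least about $\sqrt{8L}$ apart. This is close in spirit to the constrained risk inequality of Brown and Low \cite{BL96}. It is the reason why good controllers jump.

Two hypotheses do not suffice for the constant term of (\ref{expansion}). If (\ref{two}) were used in place of (\ref{one}), each risk $K(a_j)$ would be shared between two gaps. The term $e^{-\tau}$ would become $e^{-\tau}/2$, and the bound would lose $\frac23\eps\ln2$. The chain avoids this loss because, as in \cite{M12}, every interior hypothesis is charged separately for its errors to the left and to the right.

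\subsection{What Is Not Settled}

We have not computed $k_0$, and the value implied by our estimates is very small. The theorems therefore say nothing about the numerical benchmark $k=0.2$, $\sigma=5$. For finite $\sigma$, the optimum is determined only up to the stated errors, and we do not describe $f$ in the far tails of $X$.

\section{Extensions}

\subsection{Arbitrary Variance and the Multidimensional Case}

Let $X\sim\mathcal N(0,\sigma^2I_m)$ and $Z\sim\mathcal N(0,I_m)$. Let $J_m^*(k,\sigma)$ be the infimum of (\ref{cost}) with squared Euclidean norms. Call a set {\it $d$--separated} if its distinct points are at least $d$ apart, and define
$$D_m(\sigma,d)=\inf\left\{\E\,\dist(X,\Lambda)^2:\ \Lambda\subset\R^m\text{ is $d$--separated}\right\}.$$

\begin{theorem}\label{vector}
For every fixed $m$, uniformly in $\sigma>0$,
$$J_m^*(k,\sigma)=k^2D_m(\sigma,\Delta)\,[1+O_m(L^{-1/2})].$$
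For $m=1$, $D_1(\sigma,\Delta)=\E\,\dist(X,\Delta\Z)^2$. Rounding to $\Delta\Z$, followed by the conditional mean, is thus optimal within a factor $1+O(L^{-1/2})$ for all $\sigma$ simultaneously.
\end{theorem}

\noindent{\it Proof.}
The function $D_m$ is nondecreasing in $d$. It is also nondecreasing in $\sigma$, because conditioning on an independent Gaussian increment of $X$ merely translates $\Lambda$. Since $D_m(t\sigma,td)=t^2D_m(\sigma,d)$, it follows that
\begin{equation}\label{scal}
D_m(\sigma,\Delta')\ge(\Delta'/\Delta)^2D_m(\sigma,\Delta),\qquad D_m(\sigma,\Delta)\ge D_m(1,1)\min\{\sigma,\Delta\}^2 .
\end{equation}
Here $D_m(1,1)>0$, because the $r$--neighborhood of a $1$--separated set has standard Gaussian measure $O_m(r^m)$.

For the converse, note that (\ref{two}) and (\ref{dich}) hold unchanged in $\R^m$. Choose a minimizer $a$ of $K$ in each well. By (\ref{dich}), $K(x)\ge|x-a|^2/6$ on that well. Extend the chosen points to a maximal $\Delta'$--separated set $\Lambda$, so that $\dist(\cdot,\Lambda)\le\Delta$ everywhere. Whether or not $x$ lies in a well,
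$$\eps|x-u|^2+K(x)\ge\frac{\eps}{1+6\eps}\,\dist(u,\Lambda)^2 .$$
Hence $J_m^*\ge\eps D_m(\sigma,\Delta')/(1+6\eps)$, and (\ref{scal}) gives the lower bound.

For the direct part, take a $\Delta$--separated set $\Lambda$ that attains $D_m(\sigma,\Delta)$ within a factor $1+\eps$. Let $f$ map to the nearest point of $\Lambda$, let $g$ be the conditional mean, and put $\pi_a=\Pr\{f(X)=a\}$. Write the posterior variance as a sum over pairs, and use $ww'/(w+w')\le\sqrt{ww'}/2$. The second term of (\ref{cost}) is then at most
$$\frac14\sum_{a\ne a'}\sqrt{\pi_a\pi_{a'}}\;|a-a'|^2e^{-|a-a'|^2/8}.$$
This is a quadratic form in the unit vector $(\sqrt{\pi_a})$. Its matrix is symmetric with zero diagonal. By counting volumes, its row sums are $O_m(\Delta^2e^{-\Delta^2/8})=O_m(\eps\Delta)$. Separating any one coordinate $a_0$, we see that the form is $O_m(\eps\Delta\sqrt{1-\pi_{a_0}})$.

Let $a_0$ be a point of $\Lambda$ nearest to the origin. As $D_m\le m\sigma^2$, we have $|a_0|\le\E|X|+\E\,\dist(X,\Lambda)\le3\sqrt m\,\sigma$. Hence
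$$1-\pi_{a_0}\le\Pr\{|X-a_0|\ge\Delta/2\}=O_m(\sigma^4/\Delta^4).$$
The second term of (\ref{cost}) is therefore $O_m(\eps\min\{\sigma,\Delta\}^2/\Delta)$. By (\ref{scal}), this gives the upper bound.

Finally, let $m=1$, and let $\Lambda=\{a_j\}_{j\in\Z}$ be a maximal $\Delta$--separated set, in increasing order, with $a_{-1}<0\le a_0$. With $t=\min\{a_0,\Delta\}$, we have $|t+j\Delta|\le|a_j|$ for all $j$. Thus, for $r\le\Delta/2$,
$$\Pr\{\dist(X,\Lambda)<r\}\le\sum_j\Pr\{|X-t-j\Delta|<r\}.$$
The density of $X$ modulo $\Delta$ is even and, by Jacobi's triple product, decreasing on $[0,\Delta/2]$. So the right side is largest at $t=0$, which shows that $\Delta\Z$ attains $D_1$. $\Box$

\medskip
The constant can also be evaluated in the plane, using two classical facts \cite{FT53}. First, a square of side $s$ contains at most $[1+o(1)]\,2s^2/(\sqrt3\Delta^2)$ points of a $\Delta$--separated set, as $s/\Delta\to\infty$. Second, for any set $\Lambda$ of $N$ points and any square $Q$,
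$$\int_Q\dist(u,\Lambda)^2\dd u\ge\frac{5}{18\sqrt3}\cdot\frac{|Q|^2}{N}.$$
Let $\sigma/\Delta\to\infty$, and cut the plane into squares of side $\sqrt{\sigma\Delta}$. The lower Riemann sums of the density of $X$ over these squares tend to one. For a maximal $\Lambda$, only points within $\Delta$ of a square matter to it. Hence $D_2\ge[\frac5{36}-o(1)]\Delta^2$. The translates of the hexagonal lattice attain $\frac5{36}\Delta^2$ on average. So, as $k\to0$ and $\sigma^2/L\to\infty$, the optimum cost {\it per coordinate} in the plane is $[\frac59+o(1)]k^2L$, compared with $[\frac23+o(1)]k^2L$ on the line.

\subsection{Other Initial Distributions}

The averaging argument of Theorem \ref{direct} applies to every distribution of $X$. Thus $J_\infty(k)$ is also the supremum of the optimum cost over all initial distributions. The proof of Theorem \ref{converse} applies to every unimodal density of finite variance, with $1/\sigma$ replaced by the supremum of the density. The same staircase is therefore asymptotically optimal for all such densities as they spread out.

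\section*{Appendix A}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

In this appendix we prove Lemma \ref{convex}. Let dots denote derivatives along a line segment in $\calS^n$. We show that
\begin{equation}\label{hess}
\ddot F_n\ge\frac\Delta2\sum_{j=1}^n|\dot\xi_j|^2 .
\end{equation}

This implies the lemma, as follows. The function $F_1-J_\infty p$ is continuous on $\calS$ by dominated convergence, is strongly convex, and has infimum zero. It therefore has a unique minimizer $\xi^*$. Next, $F_n$ is invariant under cyclic shifts. Let $\bar\xi$ be the mean of $\xi_1,\dots,\xi_n$. Averaging over the shifts gives
$$F_n(\xi_1,\dots,\xi_n)\ge F_n(\bar\xi,\dots,\bar\xi)=nF_1(\bar\xi)\ge J_\infty\ell .$$
So $F_n-J_\infty\ell$ attains its minimum, zero, at $(\xi^*,\dots,\xi^*)$. Integrating (\ref{hess}) twice along a segment from that point gives the stated inequality.

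\medskip\noindent{\it The first term of $F_n$.}
One step contributes
$$\eps\Big[\frac{\alpha^3+\beta^3}3-2p^2\int_0^1s\psi(s)\dd s+p\|\psi\|^2\Big].$$
The second derivative is
$$\eps\Big[2\alpha\dot\alpha^2+2\beta\dot\beta^2-4\dot p^2\!\int s\psi-8p\dot p\!\int s\dot\psi+4\dot p\!\int\psi\dot\psi+2p\|\dot\psi\|^2\Big].$$
Since $|\dot p|\,\|\dot\psi\|\le|\dot\xi|^2/\sqrt\eps$, (\ref{S}) shows that this is at least
\begin{equation}\label{first}
\eps\Delta(\dot\alpha^2+\dot\beta^2)-o(1)|\dot\xi|^2 .
\end{equation}

\medskip\noindent{\it The second term of $F_n$.}
Extend the indices periodically. Let $c_l$ be the level of step $l$, so that $c_{l+1}-c_l=\beta_l+\alpha_{l+1}$. Put
$$\zeta_l(s)=y-c_l-\psi_l(s),\qquad w_l(s)=p_l\phi(\zeta_l(s)),\qquad q=\sum_l\int_0^1w_l(s)\dd s .$$
Writing the posterior variance as a sum over pairs, and using periodicity, the second term is
$$\sum_{i=1}^n\Big(\tfrac12M_{ii}+\sum_{j>i}M_{ij}\Big),\qquad M_{ij}=\int_0^1\!\!\int_0^1\!\!\int_\R r^2W\dd y\dd s\dd s',$$
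where
$$r=c_j+\psi_j(s')-c_i-\psi_i(s),\qquad W=w_i(s)w_j(s')/q .$$
Fix $i\le j$ and put $\nu=j-i$. Substitute $y=(c_i+c_j)/2+z$, and differentiate at fixed $z$. The velocities $\dot\psi_l$ are bounded, so the Gaussian bounds below justify differentiation under the sums and integrals. The first two derivatives of $\ln w_l$ are
$$\rho_l=\dot p_l/p_l-\zeta_l\dot\zeta_l\qquad\text{and}\qquad-v_l=-(\dot p_l/p_l)^2-\dot\zeta_l^2 .$$
Let $\langle\cdot\rangle$ and ${\rm Var}$ denote mean and variance over $(l,s)$ with the weights $w_l(s)/q$. The first two derivatives of $\ln q$ are $\langle\rho\rangle$ and ${\rm Var}(\rho)-\langle v\rangle$. Thus $\ln W$ has first derivative $\lambda$ and second derivative at least $-\mu$, where
$$\lambda=\rho_i(s)+\rho_j(s')-\langle\rho\rangle,\qquad\mu=v_i(s)+v_j(s')+{\rm Var}(\rho).$$
Consequently, $T=r^2W$ satisfies
\begin{equation}\label{T}
\ddot T\ge W\left[(2\dot r+r\lambda)^2-2\dot r^2-r^2\mu\right].
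\end{equation}

\medskip\noindent{\it Preliminary bounds.}
Some level is within $0.51\Delta$ of $y$, so $q\ge c\Delta\phi(0.6\Delta)$. Also, if $|\zeta_l(s)|\le\Delta$, then $w_l$ varies by a factor of at most two over $[0,1]$. Hence
\begin{equation}\label{post}
w_l/q\le C\ \text{ always},\qquad w_l/q\le Ce^{-\zeta_l^2/4}\ \text{ if }|\zeta_l|\ge\Delta .
\end{equation}
In particular, $W\le C\min\{w_i(s),w_j(s')\}$. One of $|\zeta_i(s)|$ and $|\zeta_j(s')|$ is at least $|z|+(c_j-c_i)/2-3\eps\Delta$. Using (\ref{S}) and $\Delta e^{-\Delta^2/8}=O(\eps)$, we obtain
\begin{equation}\label{W}
W\le\begin{cases}C\Delta e^{-z^2/3},&\nu=0,\\ C\eps e^{-\Delta|z|/3},&\nu=1,\\ \eps^3e^{-3\nu-z^2/2},&\nu\ge2.\end{cases}
\end{equation}
To bound the velocities, define
$$N_i^2=\sum_{l\in\Z}2^{-|l-i|}\big(\dot\alpha_l^2+\dot\beta_l^2+\|\dot\psi_l\|^2\big),\qquad G^2=N_i^2+\dot\psi_i(s)^2+\dot\psi_j(s')^2 .$$
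Then
\begin{equation}\label{N}
\eps\sum_{i=1}^nN_i^2\le3\sum_{i=1}^n|\dot\xi_i|^2,\qquad\int_0^1\!\!\int_0^1G^2\dd s\dd s'\le3\cdot2^\nu N_i^2 .
\end{equation}
Summing the increments of the levels gives $\dot p_l^2+\|\dot\zeta_l\|^2\le C(2^\nu+2^{|l-i|})N_i^2$. Moreover, $|l-i|\le\nu+|z|+2|\zeta_l|/\Delta+1$. With (\ref{post}), this yields $\langle\rho^2\rangle\le C\Delta^22^{\nu+|z|}N_i^2$. For the two points $(i,s)$ and $(j,s')$, we have $|\zeta|\le|z|+\nu\Delta+1$ and $\dot\zeta^2\le C2^\nu G^2$. Altogether,
\begin{equation}\label{crude}
\dot r^2+\lambda^2+\mu\le C\Delta^2e^{\nu+|z|}G^2 .
\end{equation}

\medskip\noindent{\it Distant steps ($\nu\ge2$).}
Drop the square in (\ref{T}), and use $r^2\le C\nu^2\Delta^2$. By (\ref{W})--(\ref{crude}),
$$\sum_{j\ge i+2}\ddot M_{ij}\ge-C\eps^3\Delta^4N_i^2=-o(\eps)N_i^2 .$$

\medskip\noindent{\it A single step ($\nu=0$).}
Here $|r|\le6\eps\Delta$, and (\ref{T}) gives $\ddot T\ge W[\dot r^2-3r^2\lambda^2-r^2\mu]$. The negative terms integrate to at most $C\eps^2\Delta^5N_i^2$. For $|z|\le\Delta/4$, the other steps contribute a fraction $o(1)$ of $q$, so $W=[1+o(1)]\Delta\phi(z)$. Also $\iint\dot r^2\dd s\dd s'=2\|\dot\psi_i\|^2$, because $\dot\psi_i$ has mean zero. Hence
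$$\tfrac12\ddot M_{ii}\ge[1-o(1)]\Delta\|\dot\psi_i\|^2-o(\eps)N_i^2 .$$

\medskip\noindent{\it Adjacent steps ($\nu=1$).}
By (\ref{T}) and (\ref{W})--(\ref{crude}), the range $|z|>1$ contributes at least $-C\eps\Delta^4e^{-\Delta/4}N_i^2=-o(\eps)N_i^2$.

For $|z|\le1$, put $d=c_j-c_i$ and $\tilde\rho_l=\rho_l+d\dot d/4$. From $\zeta_i=z+d/2-\psi_i$ and $\zeta_j=z-d/2-\psi_j$, we get
$$\tilde\rho_i=\frac{\dot p_i}{p_i}-\frac{(z-\psi_i)\dot d}2+\zeta_i\dot\psi_i,\qquad
\tilde\rho_j=\frac{\dot p_j}{p_j}+\frac{(z-\psi_j)\dot d}2+\zeta_j\dot\psi_j .$$
All other steps have $|\zeta_l|\ge\Delta$. By (\ref{post}), they contribute at most $N_i^2/\Delta^2$ to $\langle\tilde\rho^2\rangle$. Put
$$U^2=\frac{N_i^2}{\Delta^2}+\Delta^2\Big[\dot\psi_i(s)^2+\dot\psi_j(s')^2+\|\dot\psi_i\|^2+\|\dot\psi_j\|^2\Big].$$
Each of $\tilde\rho_i(s)^2$, $\tilde\rho_j(s')^2$, $\langle\tilde\rho^2\rangle$, $v_i(s)$, $v_j(s')$ and $\dot r^2$ is then at most $C(\dot d^2+U^2)$. Since ${\rm Var}(\rho)\le\langle\tilde\rho^2\rangle$,
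$$\lambda=-d\dot d/4+O(|\dot d|+U),\qquad\mu\le C(\dot d^2+U^2).$$
As both $r$ and $d$ are asymptotic to $\Delta$, which is large, (\ref{T}) gives
$$\ddot T\ge r^2W\Big[\frac{d^2\dot d^2}{32}-C(\dot d^2+U^2)\Big]\ge-Cr^2WU^2 .$$
By (\ref{W}), $\int r^2W\dd z\le C\eps\Delta$. Therefore
$$\ddot M_{i,i+1}\ge-o(\eps)N_i^2-C\eps\Delta^3\big(\|\dot\psi_i\|^2+\|\dot\psi_{i+1}\|^2\big).$$

Add the three cases to (\ref{first}), sum over $i$, and use (\ref{N}). The result is $\ddot F_n\ge[1-o(1)]\Delta\sum_i|\dot\xi_i|^2$, which proves (\ref{hess}). $\Box$

\section*{Appendix B}
\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

In this appendix we prove Lemma \ref{run}. By (\ref{reg}), $K^\pm(a_j)=\kappa_j^\pm\le4\eps$ for $0\le j\le n$.

\medskip\noindent{\it Location of the jumps.}
Let $V_j(u)$ be the minimum in (\ref{V}) with $x$ restricted to well $j$, and let $f_j(u)$ be the minimizer. Since $K''\ge1$ on the well, $f_j$ is unique, nondecreasing and $2\eps$--Lipschitz. Also $f_j(a_j)=a_j$ and $V_j'(u)=2\eps[u-f_j(u)]$.

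On gap $j$ we have $V\le8\eps+\eps d_j^2/4<\eps\Delta^2/2$. By (\ref{wellbound}), every minimizer in (\ref{V}) then lies in well $j$ or in well $j+1$. The difference $V_j-V_{j+1}$ has derivative $2\eps(f_{j+1}-f_j)>0$. By (\ref{wellbound}) and the bound $V_j(u)\le K(a_j)+\eps(u-a_j)^2$, on this gap it equals
$$K(a_j)-K(a_{j+1})+2\eps d_j\Big(u-\frac{a_j+a_{j+1}}2\Big)+O(\eps^2\Delta^2).$$
So it has a single zero $b_{j+1}$, within $5/\Delta$ of the midpoint of the gap. With (\ref{reg}),
\begin{equation}\label{halves}
|b_{j+1}-a_j-\Delta/2|\le12/\Delta,\qquad|a_{j+1}-b_{j+1}-\Delta/2|\le12/\Delta .
\end{equation}
The minimizer in (\ref{V}), which we call $\hat f$, equals $f_j$ to the left of $b_{j+1}$ and $f_{j+1}$ to its right. Its jump is $d_j+O(\eps\Delta)$. On $(b_j,b_{j+1})$ it takes the value $a_j$ and oscillates by at most $3\eps\Delta$. Taking its mean as the level, we see from (\ref{halves}) that this piece satisfies (\ref{S}).

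\medskip\noindent{\it The slope.}
Let $x$ lie in a regular well, and put $\eta=g(x+Z)-x$. The next bottom on the right is $x+d$, with $0.9\Delta\le d\le1.1\Delta$. For $z\ge d$,
$$z^2\phi(z)\le d^2e^{-d^2/2}\phi(z-d).$$
Hence $\E[\eta^2Z^2;Z>d]\le d^2e^{-d^2/2}[2K(x+d)+2d^2]$. The left tail is bounded in the same way, and so
\begin{equation}\label{tail}
\E[\eta^2Z^2]\le2\Delta^2K(x)+\eps^2 .
\end{equation}
By (\ref{K2}), $K''(x)=2+O(\sqrt\eps\Delta)$. Since $K(\hat f(u))\le V(u)<\eps\Delta^2$, the point $\hat f(u)$ is interior to its well, and $2\eps(\hat f-u)+K'(\hat f)=0$. By the implicit function theorem, $\hat f$ is smooth between its jumps, with
$$\hat f'=\frac{2\eps}{2\eps+K''(\hat f)}=\eps[1+O(\sqrt\eps\Delta)].$$

\medskip\noindent{\it Closing the run.}
Let $I=[a_0,a_n)$ and $\ell=a_n-a_0$. Extend $\hat f$ from $I$ to a function $\tilde f$ on $\R$ by $\tilde f(u+\ell)=\tilde f(u)+\ell$. Since $\hat f(a_0)=a_0$ and $\hat f(a_n)=a_n$, the two half--steps at the ends of $I$ join continuously. By (\ref{halves}), they form a step $\xi_n\in\calS$. So $\tilde f$ is a nondecreasing staircase with steps $\xi_1,\dots,\xi_n$.

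In (\ref{Fn}), take $I$ as the period and $v=g(y)$. With $\Psi(u,y)=[g(y)-\tilde f(u)]^2\phi(y-\tilde f(u))$, this gives
\begin{equation}\label{cut}
F_n-\int_IV\le\int_{u\notin I}\int_{y\in I}\Psi\dd y\dd u-\int_{u\in I}\int_{y\notin I}\Psi\dd y\dd u .
\end{equation}
We estimate the contribution of the left end of $I$ to each integral.

In the first integral, let $u<a_0$, and write $\tilde f(u)=a_0-t$ with $t\ge0$. For $y\ge a_0$ we have $\phi(y-a_0+t)\le e^{-t^2/2}\phi(y-a_0)$. The inner integral is therefore at most $e^{-t^2/2}\big(\sqrt{\kappa_0^+}+t\big)^2$. On the half--step adjoining $a_0$, $t\le2\eps\Delta$, and the contribution is at most $\frac\Delta2\kappa_0^++o(\eps\Delta)$. On the $\nu$--th step beyond it, $0.9\nu\Delta\le t\le1.1\nu\Delta$. All of these steps together contribute $O(\Delta^3e^{-0.4\Delta^2})=o(\eps\Delta)$.

In the second integral, keep only $a_0\le u<b_1$ and $y<a_0$. Write $\tilde f(u)=a_0+t$, with $0\le t\le2\eps\Delta$, and put $z=y-a_0$ and $\eta=g(y)-a_0$. Then
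$$\Psi=(\eta-t)^2e^{-t|z|-t^2/2}\phi(z)\ge\left[\eta^2(1-t|z|-t^2)-2t|\eta|\right]\phi(z).$$
By (\ref{tail}) and $K(a_0)\le8\eps$, the integral over $z<0$ is at least $\kappa_0^--o(\eps)$. The contribution is thus at least $\frac\Delta2\kappa_0^--o(\eps\Delta)$.

The left end therefore contributes at most $H_0+o(\eps\Delta)$ to (\ref{cut}). By reflection, the right end contributes at most $-H_n+o(\eps\Delta)$. Hence
$$\sum_{j=0}^{n-1}\Gamma_j=\int_IV+H_0-H_n\ge F_n(\xi_1,\dots,\xi_n)-o(\eps\Delta).$$
Lemma \ref{convex} now gives the inequality of Lemma \ref{run}. $\Box$

\end{document}
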